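# An all-genus formula for weighted blowups in orbifold Gromov–Witten theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit formula, in all genera and with all descendant insertions, for the Gromov–Witten theory of a weighted blowup of a smooth projective Deligne–Mumford stack. Its only inputs are the theories of the ambient stack and of the centre, and classical cohomological data. In particular, the theory of the exceptional divisor, which the theorem of Chen–Du–Wang requires, is not needed. We deduce a decomposition of orbifold quantum cohomology, and show that the Virasoro constraints pass in both directions through weighted blowups.

## 1. Introduction

Let $X$ be a connected smooth proper Deligne–Mumford stack over $\mathbb C$ with projective coarse space $|X|$. As in [T], we assume that $X$ is a quotient of a quasi-projective scheme by a linear algebraic group. Let $\iota:S\to X$ be a connected smooth closed substack of codimension $n$, with normal bundle $N$.

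Fix positive integers $a_1,\dots,a_n$ and ideals $\mathcal I_k\subset\mathcal O_X$. We assume that étale locally $S$ is cut out by coordinates $x_1,\dots,x_n$ such that $\mathcal I_k$ is generated by the monomials of weight at least $k$, where $x_i$ has weight $a_i$. The *weighted blowup* is the stacky Proj $\tilde X=\mathcal Proj\bigoplus_k\mathcal I_k$. Let $D$ be its exceptional divisor and put
$$r=a_1+\dots+a_n.$$
We assume $r\ge2$, since otherwise $\tilde X=X$. Ordinary blowups and root stacks are special cases. Curve classes are taken in rational homology.

### Previous results

* **Determination in all genera.** Fan [F] proved that the theory of an ordinary blowup of a smooth projective variety is determined by the theories of $X$ and $S$ and topological data. For weighted blowups of symplectic orbifolds, Chen, Du and Wang [CDW] proved determination by the theories of $X$, $S$ **and $D$**, with topological data. Both results are recursive algorithms.
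* **Decomposition in genus zero.** For ordinary blowups of smooth projective varieties, Iritani [I] decomposed the quantum $D$-module of $\tilde X$ into that of $X$ and $r-1$ copies of that of $S$. Gu, Yu and Yu [GYY] extended this to simple GIT wall-crossings. The extension of Iritani's theorem to twisted sectors is listed as open in [L], even for finite quotients.
* **Formulas in higher genus.** These are known for special centres or under positivity conditions; see [LY] and its references.
* **Virasoro constraints.** They pass to split toric bundles [CGT] and to projective bundles over varieties [O1]. The proof for complete intersections in [O2] includes a transfer, by degeneration, to the blowups of varieties that occur in its induction.

### New results

Our main result, Theorem 4 in §3, is the identity
$$Z_{\tilde X}^{\tilde\tau}\ \propto\ R^{\#}\Big(Z_X^{\sigma_0}[R_01]\cdot\prod_{j=1}^{r-1}Z_S^{\sigma_j}[R_j1]\Big).$$
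The $Z$'s are all-genus potentials. The operation $R^\#$ is a finite sum over graphs in each genus and degree. The matrix $R$ and the classes $\sigma_j$ are given by explicit hypergeometric expressions in Chern roots. No positivity, splitting or semisimplicity is assumed. To my knowledge the formula is new in positive genus even for ordinary blowups of varieties.

By *classical data* we mean the cohomology rings of $X$, $S$ and their inertia stacks $IX$, $IS$, with their pairings and pullback maps, together with the Chern classes of the eigenbundles on $IS$ of the weight-graded pieces of $N$.

**Corollary 1.** *The descendant Gromov–Witten theory of $\tilde X$ is given explicitly by those of $X$ and $S$ and the classical data. Conversely, the theory of $X$ is determined by that of $\tilde X$ and the classical data.*

**Corollary 2.** *After a formal invertible change of variables and extension of scalars, the big orbifold quantum $D$-module of $\tilde X$ is the direct sum of that of $X$ and $r-1$ copies of that of $S$. The decomposition respects the pairings and the connection in the $z$-direction.*

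**Corollary 3.** *If $X$ and $S$ satisfy the Virasoro constraints, so does $\tilde X$. If $\tilde X$ satisfies them, so does $X$, and so does $S$ provided $\iota_*$ is injective on curve classes. In particular, the Virasoro conjecture is birationally invariant for smooth projective varieties of dimension at most three.*

We work in the algebraic category and make no claim about the non-algebraic symplectic orbifolds allowed in [CDW].

### Method and credit

We localize on a master space $W$ with fixed loci $X$, $S$ and $\tilde X$. This splits one copy of the theory of $X$ and one copy of the theory of $S$ off the theory of $W$. These factors are defined only over algebraic extensions of the field of definition of the theory of $W$. Their Galois conjugates are therefore factors too, and the conjugates exhaust the part belonging to $\tilde X$.

The master space and the transforms $\mathcal F_j$ below are weighted versions of Iritani's [I]. The organization of localization follows [G1, CGT, O1]. Monodromy of a spectral cover is used in [O1] to transport Virasoro equations for projective bundles; here we transport the whole theory. Lemma 7 is a form of a technique of Brown [B].

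## 2. Potentials

Write $H_Y=H^*(IY;\mathbb C)$, with orbifold pairing $\eta$ and dual bases $\phi_a,\phi^a$. Invariants are those of [AGV, T], with $\psi$-classes taken on coarse curves. Odd classes carry Koszul signs. **An insertion $az^k$ means $(-\psi)^k\mathrm{ev}^*a$.**

We write $[\,\cdot\,]_+$ for the part with nonnegative powers of $z$, and $A^*(z)$ for the adjoint of $A(-z)$. We call $A$ *symplectic* if $A^{-1}=A^*$. The integer $M$ is sufficiently divisible.

### 2.1. Graph sums

Let $\beta$ be an effective curve class on $|X|$. Call $(g,m,\beta)$ *stable* if $\beta\neq0$ or $2g-2+m>0$. A *potential* on a paired space $H$ is a series
$$Z(t)=\exp\sum_{\text{stable}}\frac{\hbar^{g-1}Q^\beta}{m!}\langle t,\dots,t\rangle_{g,m,\beta},\qquad t\in H[[z]],$$
in which each correlator vanishes on high powers of $z$. The sign $\propto$ means equality up to a factor independent of $t$.

For a symplectic map $A:H'[[z]]\to H[[z]]$, define Givental's operation
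$$(A^\#Z)(t)=\big(e^{\frac\hbar2V_A(\partial,\partial)}Z\big)(At),\qquad V_A=\frac{(A(z)\otimes A(w))\,\eta'^{-1}-\eta^{-1}}{z+w}.$$
A correlator of $A^\#Z$ is a **finite** sum over connected graphs with stable vertices. Vertices carry correlators of $Z$, legs carry $A$, and edges carry $V_A$. Since $V_{AB}=V_A+(A\otimes A)V_B$, we have $(AB)^\#=B^\#A^\#$.

### 2.2. Ancestors relative to $X$

Each of our targets $Y$ maps to $X$, and its theory may be equivariant or twisted. The variable $Q$ records the image of a curve class in $X$. The remaining *fibre* Novikov variables belong to the coefficient ring, and *small* means of positive order in them. A curve class is *vertical* if its image in $X$ is zero.

Let $\langle\!\langle\cdots\rangle\!\rangle_\epsilon$ be the sum of the vertical genus-zero invariants with any number $l$ of extra insertions $\epsilon$, weighted by $1/l!$. For small $\epsilon(z)$ and small $\tau\in H_Y$, put
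$$J(\epsilon)=z+\epsilon+\sum_a\Big\langle\!\!\Big\langle\frac{\phi_a}{z-\psi}\Big\rangle\!\!\Big\rangle_\epsilon\phi^a,\qquad L_\tau a=\partial_aJ(\tau),$$
$$\mathcal V_\epsilon=\frac{\eta^{-1}}{z+w}+\sum_{a,b}\Big\langle\!\!\Big\langle\frac{\phi_a}{z-\psi},\frac{\phi_b}{w-\psi}\Big\rangle\!\!\Big\rangle_\epsilon\phi^a\otimes\phi^b .$$
The following genus-zero facts are standard [G2, CG]. The operator $L_\tau$ is symplectic. For each small $\epsilon$ there is a unique small $u\in H_Y$ such that $[L_u^{-1}(z+\epsilon)]_+=zv$ with $v$ regular in $z$. Moreover
$$J(\epsilon)=zL_uv,\qquad dJ_\epsilon(f)=L_u[L_u^{-1}f]_+,\qquad \mathcal V_\epsilon=\frac{(L_u(z)\otimes L_u(w))\,\eta^{-1}}{z+w}.\tag{2.1}$$

Let $Z_Y^\tau$ be the potential whose correlators are the invariants of $Y$ with any number of extra insertions $\tau$, with $\psi_i$ replaced by the class $\bar\psi_i$ pulled back from $\overline M_{g,m}(|X|,\beta)$. When $v-1$ is small, put
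$$Z_Y^\tau[v](t)=Z_Y^\tau(t+z(v-1)).$$

The class $\psi_i-\bar\psi_i$ is the virtual divisor where marking $i$ lies on a vertical rational tail carrying no other of the first $m$ markings. The Kontsevich–Manin argument [KM; CG, Appendix 2] therefore applies, and gives the following for $\epsilon,u,v$ as above.

**(KM)** *A stable correlator with background $\epsilon$ and insertions $(-\bar\psi)^{k_i}f_i(-\psi)$ equals the correlator of $Z_Y^u[v]$ with insertions $z^{k_i}[L_u^{-1}f_i]_+$.*

For $\epsilon=u$ this is the usual induction using the splitting axiom. In general, apply that case also to the markings carrying $\epsilon-u$, and note that $[L_u^{-1}(\epsilon-u)]_+=z(v-1)$. These insertions are divisible by $z$, so it does not matter whether they are forgotten in defining the other $\bar\psi_i$. Indeed, a product of $l$ cotangent classes vanishes on $\overline M_{0,l+2}$.

### 2.3. The factors

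Let $F=X$ or $S$. Take even **untwisted** classes $\sigma\in H^*(F)$ and $v\in H^*(F)[[z]]$, with coefficients in a field. Assume that the scalar term $c$ of $v$ is nonzero. Define $Z_F^\sigma[v]$ by the correlators
$$c^{2-2g-m}\sum_{l\ge0}\frac1{l!}\big\langle t_1,\dots,t_m,\ \underbrace{z(v/c-1),\dots,z(v/c-1)}_{l}\ ;\ e^{\kappa(\sigma)}\big\rangle^F_{g,m+l,\beta}.\tag{2.2}$$
Here $\kappa(\sigma)$ is the pushforward of $\mathrm{ev}^*\sigma$ from the universal curve, and we sum over the classes on $F$ that map to $\beta$. For small $\sigma$ and $v-1$ this agrees with §2.2, by the dilaton equation.

The sum (2.2) is finite for dimension reasons. The $H^0$-part of $\sigma$ does not enter, and its $H^2$-part enters only through the character $\beta\mapsto e^{\int_\beta\sigma}$. Thus (2.2) is a **polynomial** in $c^{-1}$, the values of this character, and the other coefficients of $\sigma$ and $v$. Field automorphisms and limits will act on $\sigma$ through these data.

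### 2.4. Quantum Riemann–Roch

Let
$$\mathsf G(w)=\exp\Big(\frac{w-w\log w}{z}-\frac12\log w-\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac zw\Big)^{2k-1}\Big).$$
This is the reciprocal of Stirling's series, and $\mathsf G(w-z)=w\,\mathsf G(w)$. For $c\in\mathbb Q$, put
$$[w]_c=\frac{\prod_{b\le0,\ b-c\in\mathbb Z}(w+bz)}{\prod_{b\le c,\ b-c\in\mathbb Z}(w+bz)}=\frac{\mathsf G(w+cz)}{\mathsf G(w-\langle-c\rangle z)},$$
where $\langle\cdot\rangle$ is the fractional part.

Twist the theory of $F=X$ or $S$ by the inverse equivariant Euler class of a bundle with nonzero torus weights. Suppose the bundle has equivariant Chern roots $w_i$ and ages $f_i\in[0,1)$ on $IF$. Write
$$\mathsf G_F=\prod_i\mathsf G(w_i-f_iz)=e^{\gamma/z}\Delta(z),$$
with $\Delta$ regular in $z$. Then, for small untwisted $u$ and $v-1$,
$$Z^u_{F,\mathrm{tw}}[v]\ \propto\ \Delta^\#Z_F^{u+\gamma}[\Delta v].\tag{2.3}$$
For $u=0$ and $v=1$ this is Tseng's theorem [T, Theorem 1] in our sign convention. To introduce $u$, apply the quantization of $e^{-u/z}$, as in (KM). It commutes up to a scalar with the quantization of the multiplication operator $\mathsf G_F$. To introduce $v$, translate $t$.

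## 3. The formula

### 3.1. Cohomology

The ideals $\mathcal I_k$ induce a weight filtration on $N$. On each component of $IS$, let $\delta_1,\dots,\delta_n$ be Chern roots of the eigenbundles of the graded pieces, where $\delta_i$ has weight $a_i$ and age $f_i\in[0,1)$. Formulas involving the $\delta_i$ are read component by component. Put $p=-[D]$ and $\mathsf e(p)=\prod_{f_i=0}(\delta_i+a_ip)$. Define
$$\mathcal A=\{\alpha=(\alpha_X,\alpha_S(p))\in H_X\oplus H_S[p]\ :\ \iota^*\alpha_X=\alpha_S(0)\}.$$

Let $\mathbf 1_d$ be the unit of the part of $I\tilde X$ on which $\mathcal O(D)$ has age $\langle d\rangle$. We recall the standard description of $H_{\tilde X}$; compare [CDW, §2.3] and [AO].

* For $d\notin\mathbb Z$, this part is a weighted projective bundle over $IS$, possibly empty over some components. Its cohomology is $H_S[p]$ modulo $\prod_{a_id-f_i\in\mathbb Z}(\delta_i+a_ip)$.
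* For $d=0$, it is the weighted blowup of $IX$ along $IS$. Its cohomology is $\mathcal A$ modulo the elements $(\iota_*\gamma(0),\mathsf e(p)\gamma(p))$ with $\gamma\in H_S[p]$. The class of $\alpha$ is $\alpha_X+(\alpha_S(p)-\alpha_S(0))$, where a factor $-p$ is read as pushforward from the exceptional divisor.

Over each component of $IS$, there are $r$ pairs $(i,d)$ with $0\le d<1$ and $a_id-f_i\in\mathbb Z$. Hence
$$\dim H_{\tilde X}=\dim H_X+(r-1)\dim H_S.\tag{3.1}$$

### 3.2. Three series

The fibre Novikov variable $q$ of $\tilde X$ records the degree against $p$. All maps on $\mathcal A$ are extended linearly over $z$ and the scalars.

**The series for $\tilde X$.** Put
$$\tilde I(\alpha)=\sum_{d\in\mathbb Q_{\ge0}}q^d\,\alpha(p+dz)\,[-p]_{-d}\prod_i[\delta_i+a_ip]_{a_id-f_i}\ \mathbf 1_d .$$
The term $d=0$ is the class of $\alpha$. For $d\ne0$, $\alpha$ means $\alpha_S$. For integral $d>0$, the factor $-p$ of $[-p]_{-d}$ is read as a pushforward. The map $\tilde I$ is homogeneous if $\deg z=\deg p=1$ and $\deg q=r-1$.

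Define a linear map $s:H_{\tilde X}\to\mathcal A[z,q^{-1/M}]$ as follows. On the part $d=0$, choose any homogeneous lift. For $0<d<1$, choose a homogeneous basis of elements $\phi(p)\mathbf 1_d$ and set
$$s(\phi(p)\mathbf 1_d)=q^{-d}\phi(p-dz)\prod_i\ \prod_{l\in\mathbb Z_{\ge0},\ f_i+l<a_id}\big(\delta_i+a_ip-(f_i+l)z\big).$$
This polynomial has the form $\mathsf e(p)\gamma(p)$, and we take $\iota_*\gamma(0)$ as its $X$-component.

By the relations in §3.1, the terms of $\tilde I(s(\phi\mathbf 1_d))$ with index less than $d$ vanish. The term with index $d$ is $\phi\mathbf 1_d$. Thus
$$\tilde I\circ s=\mathrm{id}+O(q^{>0}).\tag{3.2}$$
Order by order in $q$, there is therefore a unique Birkhoff factorization
$$\tilde I\circ s=\tilde L\,\tilde P,\qquad \tilde L=\mathrm{id}+O(z^{-1}),\quad\tilde P\text{ regular in }z.$$
By homogeneity, $\tilde P$ and $\tilde P^{-1}$ are polynomial in $q^{1/M}$ and $z$.

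For $d>0$, the $d$-th term of $\tilde I(1)$ has order at most $\lceil d\rceil-1-\sum_i\lceil a_id\rceil$ in $z$. Hence $\tilde I(1)=1+\tilde\tau/z+O(z^{-2})$, where
$$\tilde\tau=0\ \text{ if }n\ge2,\qquad \tilde\tau=q^{1/r}\mathbf 1_{1/r}\ \text{ if }n=1.$$
In the second case $\mathbf 1_{1/r}$ is taken over the untwisted sector of $S$.

**The series for $X$.** Put $\mathcal F_0(\alpha)=\sum_{k\ge0}q^{-k}C_k(\alpha)$, where $C_0(\alpha)=\alpha_X$ and
$$C_k(\alpha)=\frac1{k!\,z^k}\ \iota_*\Big(\alpha_S(-kz)\prod_i\ \prod_{0<b<a_ik+f_i,\ b-f_i\in\mathbb Z}(\delta_i-bz)\Big)\qquad(k\ge1).$$
The map $C_k$ raises degree by $k(r-1)$, so the sum converges in $H_X((z))$. Put $\sigma_0=\operatorname{Res}_{z=0}\log\mathcal F_0(1)$. By degree, $\sigma_0\in H^{\ge4}(X)$.

**The series for $S$.** Let $\Phi=\phi(p,z)e^{\varphi(p)/z}$ with $\phi$ regular in $z$. Let $\int_{p_*}\Phi$ denote the formal Laplace expansion of $(2\pi z)^{-1/2}\int\Phi\,dp$ at a nondegenerate critical point $p_*$. It equals $e^{\varphi(p_*)/z}$ times a power series in $z$, its *regular part*. If $\varphi$ has nilpotent coefficients, we use the nilpotent deformation of $p_*$. The expansion is invariant under $p\mapsto p+cz$ and commutes with differentiation in parameters.

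Let $p_1,\dots,p_{r-1}$ be the roots of $p^{r-1}\prod a_i^{a_i}=-q$. Put
$$\mathsf G_N(p)=\mathsf G(-p)\prod_i\mathsf G(\delta_i+a_ip-f_iz),\qquad \mathcal F_j(\alpha)=\int_{p_j}q^{p/z}\,\mathsf G_N(p)\,\alpha_S(p).$$
Let $\sigma_j\in H^*(S)$ be the critical value. We use $\log(a_ip)=\log a_i+\log p$ and $\log(-p)=\log p+\pi\sqrt{-1}$, and the branch of $\log q$ that makes $p_j$ critical. The branch of $\log p_j$ and the square root of the Hessian are arbitrary.

### 3.3. Statement

**Theorem 4.**

1. *The matrix $\tilde L$ is the operator $L_{\tilde\tau}$ of $\tilde X$.*
2. *The maps $R_j=e^{-\sigma_j/z}\mathcal F_j\circ s\circ\tilde P^{-1}$ are regular in $z$. They form a symplectic isomorphism*
$$R=(R_0,\dots,R_{r-1}):H_{\tilde X}[[z]]\to(H_X\oplus H_S^{\oplus(r-1)})[[z]]$$
*over $\mathbb C[q^{\pm1/M}]$, and $R_j\tilde L^{-1}\tilde I(\alpha)=e^{-\sigma_j/z}\mathcal F_j(\alpha)$ for all $\alpha\in\mathcal A$.*
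3. *In all genera,*
$$Z_{\tilde X}^{\tilde\tau}\ \propto\ R^{\#}\Big(Z_X^{\sigma_0}[R_01]\cdot\prod_{j=1}^{r-1}Z_S^{\sigma_j}[R_j1]\Big).$$

The truth of the theorem does not depend on the branch choices. A change of sign of $R_j$ cancels against $c^{2-2g-m}$ in (2.2). Changing $\log p_j$ multiplies $\mathcal F_j$ by a power of $\pm\exp\big(2\pi\sqrt{-1}(\sum f_i-c_1(N)/z)\big)$. This has no effect either: on a twisted curve, the degree of $N$ minus the sum of its ages at the markings is an integer.

**Example.** Blow up a point of a smooth surface. Then $\sigma_0=q^{-1}[\mathrm{pt}]$. For one choice of sign,
$$R_1p=\sqrt{-1},\qquad R_11=-\sqrt{-1}\,q^{-1}(1-z/q+\cdots).$$
For $\langle p\rangle_{1,1,0}$, only the genus-one $S$-vertex contributes. It gives $(-q)(-1/q)\cdot\frac1{24}=\frac1{24}$, in agreement with $-\frac1{24}\int c_1(\tilde X)\,p$.

## 4. Localization on the master space

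Let $W$ be the weighted blowup of $X\times\mathbb P^1$ along $S\times\{0\}$ with weights $(a_1,\dots,a_n,1)$. Let $T=\mathbb C^*$ act on $\mathbb P^1$ with tangent weight $\lambda$ at $0$. Write $H_W=H_T^*(IW)$. Let $-p$ be the equivariant class of the exceptional divisor and $h$ that of $X_\infty=X\times\{\infty\}$.

There are three fixed components: $X_\infty$, the strict transform $\tilde X$ of $X\times\{0\}$, and the copy of $S$ where the strict transform of $S\times\mathbb P^1$ meets the exceptional divisor.

| component | $p$ | $h$ | normal Chern roots |
|---|---|---|---|
| $X_\infty$ | $0$ | $-\lambda$ | $-\lambda$ |
| $S$ | $-\lambda$ | $0$ | $\delta_i-a_i\lambda$ and $\lambda$ |
| $\tilde X$ | $p$ | $0$ | $p+\lambda$ |

A curve with $p$-degree $d$ and $h$-degree $e$ has weight $Q^\beta x^dy^e$. The class $h$ is nef. The class $p+h$ is represented by $\tilde X$, on which it is relatively ample, so it becomes nef after adding an ample class from $X$. Hence $e\ge0$, and $d+e$ is bounded below for fixed $\beta$, and $d+e\ge0$ for vertical curves.

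We use $x^{1/M}$ and $y/x$ as fibre variables. Since $c_1(W)=c_1(X)+rp+2h$, we set $\deg x=r$ and $\deg y=2$.

After inverting $\lambda$, identify $H_W$ with the state space of $W^T$. The label "fix" denotes the theory of $W^T$ twisted by the inverse Euler class of its normal bundle. The coefficients of $L^W_\tau$ are rational in $z$; in this section we expand them at $z=0$.

**Proposition 5.** *For small $\tau\in H_W$ there are a small $u$ and a symplectic $A(z)$, regular in $z$ and with $A-\mathrm{id}$ small, such that*
$$L^W_\tau=L_u^{\mathrm{fix}}A,\qquad Z_W^\tau=A^\#\,Z^u_{\mathrm{fix}}[A1].$$

*Proof.* Apply virtual localization [GP]. For a $T$-fixed stable map, call the one-dimensional connected components of the preimage of $W^T$ *vertices*. Every other irreducible component covers an orbit closure. Such a *cover* is rational and vertical, and its special points lie at its two ends.

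A node between a vertex and a cover has nonzero smoothing weight, so it persists on the whole connected component of the fixed locus. Cut these nodes. By the splitting axiom [AGV], the localization contribution is the contraction of the contributions of the pieces with $\eta^{-1}$, with one factor $1/(-\psi-\psi')$ for each cut node. A vertex contributes its twisted virtual class. The other pieces are chains of covers. We never evaluate their contributions, so it does not matter that they move in families.

Let $\epsilon(z)$ be $\tau$ plus those contributions to $J^W(\tau)$ in which the distinguished marking lies on a cover. Let $\mathcal E(z,w)$ be the sum of the contributions to $\mathcal V^W_\tau$ in which both distinguished markings lie on covers. The cotangent weights at these markings are nonzero, so $\epsilon$ and $\mathcal E$ are regular at the origin. The node factor shows that attaching such a piece to a vertex amounts to substituting $z=-\psi$.

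Sorting contributions by the position of the distinguished markings gives
$$J^W(\tau)=J^{\mathrm{fix}}(\epsilon),\qquad \mathcal V^W_\tau=\mathcal V_\epsilon^{\mathrm{fix}}+(dJ_\epsilon^{\mathrm{fix}}\otimes dJ^{\mathrm{fix}}_\epsilon)\,\mathcal E.$$
In the second identity, $\mathcal V^{\mathrm{fix}}_\epsilon$ accounts for both markings lying on the same vertex.

Let $u,v$ be attached to $\epsilon$ as in (2.1), and write $L=L_u^{\mathrm{fix}}$. Differentiating the first identity in $\tau$ gives
$$L^W_\tau=LA,\qquad Aa=[L^{-1}\partial_a\epsilon]_+ .$$
Thus $A$ is regular and symplectic. Since $J^W(\tau)=zL^W_\tau1$, we have $v=A1$. By (2.1), the second identity becomes
$$[(L^{-1}\otimes L^{-1})\mathcal E]_+=V_A .$$

Now consider a stable correlator of $Z_W^\tau$. In each localization graph, forget the $\tau$-markings and repeatedly contract the vertical rational pieces with at most two special points. All covers disappear, and a graph with stable vertices remains. The class $\bar\psi_i$ becomes the relative ancestor class of the corresponding leg at its vertex.

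Sum over the contracted parts. Each remaining vertex acquires the background $\epsilon$, each edge carries $\mathcal E$, and a leg labelled $a$ carries $\partial_a\epsilon$. By (KM), these become correlators of $Z^u_{\mathrm{fix}}[A1]$, with $V_A$ on the edges and $A$ on the legs. ∎

Suppose $\tau$ is even and lies over the untwisted sector of $X$. Then so do $u$ and $A1$. For $F=X_\infty$ or $S$ there are no nonzero vertical classes, so $L^{\mathrm{fix}}_u$ acts on $H_F$ as $e^{u_F/z}$. Applying (2.3) to these two components gives
$$Z_W^\tau\propto(B_\infty,B_S,\tilde A)^\#\Big(Z_X^{\sigma_\infty}[B_\infty1]\cdot Z_S^{\sigma_S}[B_S1]\cdot Z^{\tilde u}_{\tilde X,\mathrm{tw}}[\tilde A1]\Big).\tag{4.1}$$
Here $\tilde A,\tilde u$ are the $\tilde X$-components of $A,u$. The maps $B_F$ are regular in $z$, and
$$\mathsf G_F\cdot(L_\tau^Wa)|_F=e^{\sigma_F/z}B_Fa.\tag{4.2}$$

## 5. The vertical genus-zero theory of $W$

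For $\alpha\in\mathcal A$ and $j\in\{0,1\}$, put
$$I(\alpha h^j)=\sum_{d,e}x^dy^e\,\alpha(p+dz)(h+ez)^j\,[h]_e\,[p+h+\lambda]_{d+e}\,[-p]_{-d}\prod_i[\delta_i+a_ip]_{a_id-f_i}\ \mathbf 1_d .$$
The sum is over $e\in\mathbb Z_{\ge0}$ and $d\in\mathbb Q_{>0}\cup\mathbb Z_{\le0}$ with $d+e\ge0$. Terms with $d\ge0$ are read as in §3.2. For $d<0$, the last product contains the factor $\mathsf e(p)$, which is read as pushforward from the inertia stack of the strict transform of $S\times\mathbb P^1$. Expanded at $z=\infty$, the series is homogeneous and has non-localized coefficients.

**Proposition 6.** *There are an even class $\tau\in H_W[[x^{1/M},y/x]]$ and a linear map $P:\mathcal A\oplus\mathcal Ah\to H_W[z][[x^{1/M},y/x]]$, both homogeneous, such that*
$$I=L_\tau^W\circ P.$$
*The class $\tau$ lies over the untwisted sector of $X$. At $y=0$ we have $\tau=0$ and $P1=1$. At $y=z=0$, the image of $P$ spans $H_W$ over $\mathbb C(\lambda,x^{1/M})$.*

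*Proof.* By (2.1), the factorization follows from the identity
$$J^W\big([zI(1)]_+-z+\varepsilon[I(\alpha h^j)]_+\big)=zI(1)+\varepsilon I(\alpha h^j)\pmod{\varepsilon^2}.\tag{5.1}$$
Evaluation maps on spaces of vertical stable maps are proper, so (5.1) also makes sense for non-proper $X$. Both sides are compatible with restriction to open substacks of $X$ and to fibres of smooth families.

*Step 1: the case $S=\emptyset$.* Here $W=X\times\mathbb P^1$, and (5.1) is the mirror theorem for $\mathbb P^1$.

*Step 2: the case where $X$ is the total space of the filtered bundle $N$.* Fix a component $S_v$ of $IS$, with unit $1_v$. Let $\mu$ be the cyclic group generated by its automorphism. Let $Y$ be the fibre of $W\to S$, a weighted blowup of $\mathbb C^n\times\mathbb P^1$.

In (5.1), at most two markings lie over twisted sectors of $S$. The composite map to $S$ has degree zero, so it is given by a torsor on a tree of spheres with at most two branch points. Its monodromy is therefore cyclic, and $H^1$ of the pullback of $T_S$ vanishes.

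Consequently the relevant moduli stack is a fibre bundle over $S_v$. Its fibre, obstruction theory and evaluation maps are those for the toric stack $[Y/\mu]\to B\mu$. The structure group is the group of $\mu$-equivariant filtered automorphisms of $\mathbb C^n$, whose equivariant cohomology injects into that of its maximal torus. The $\varepsilon$-terms of (5.1) are $H^*(S_v)$-linear in $\alpha$. So it suffices to prove (5.1) torus-equivariantly for $[Y/\mu]$ and $\alpha=p^i1_v$, and then substitute the $\delta_i$ for the torus weights.

The toric divisor classes of $[Y/\mu]$ are $\delta_i+a_ip$, $-p$, $p+h+\lambda$ and $h$. Up to the usual exponential prefactor, $zI(1)$ is its $I$-function. Likewise $I(1_v)$ is the derivative at zero of its extended $I$-function in the variable of the box element $v$. By [CCIT, Theorem 31], the extended $I$-function of a toric Deligne–Mumford stack with semiprojective coarse space lies on its equivariant Givental cone. Hence $zI(1)$ lies on the cone and $I(1_v)$ is tangent there.

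The operators $p+zx\partial_x$ and $h+zy\partial_y$ preserve this family of tangent spaces. They produce all $I(p^ih^j1_v)$ from $I(1_v)$. This proves (5.1) for $N$, also equivariantly for the scaling action of $\mathbb G_m$.

*Step 3: the general case.* Let $\mathcal X\to\mathbb A^1$ be the deformation of $X$ to $N$, with its $\mathbb G_m$-action. The weighted structure extends along $S\times\mathbb A^1$: use the monomials in the coordinates $x_i/t$, where $t$ is the coordinate on $\mathbb A^1$. The class $\alpha$ extends by pullback. Let $\xi$ be a coefficient of the difference of the two sides of (5.1) for $\mathcal X$, computed $T\times\mathbb G_m$-equivariantly.

Restrict $\xi$ to the inertia stack $I\mathcal Y$ of one of the three $T$-fixed components. By Step 1 it vanishes away from the preimage $I\mathcal Z$ of the centre. So it is the pushforward of a class $\zeta$ on $I\mathcal Z$.

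The stack $I\mathcal Z$ is smooth and proper over $\mathbb A^1$. Its $\mathbb G_m$-equivariant cohomology is therefore that of the central fibre $I\mathcal Z_0$, and is torsion-free. There are no $\mathbb G_m$-fixed points in $\mathcal Y_0\setminus\mathcal Z_0$. By the localization theorem, pushforward from $I\mathcal Z_0$ to $I\mathcal Y_0$ is injective. Step 2 now gives $\zeta=0$.

Restricting to the fibre $X$, we find that (5.1) holds on $W^T$, and hence on $W$.

*Step 4: the assertions at $y=0$.* The count of powers of $z$ in §3.2, with the extra factor $[p+h+\lambda]_d$, gives $I(1)=1+O(z^{-2})$. So $\tau=0$ and $P1=1$.

At $y=0$, the operator $L^W$ is the identity on the summand $H_{X_\infty}$. It preserves $H_S\oplus H_{\tilde X}$, where it equals $\mathrm{id}+O(x^{>0})$. The elements $P(\alpha h)$ span $H_{X_\infty}$.

For the other summands, extend scalars, put $q=x/\lambda$, and work modulo $H_{X_\infty}$ and positive powers of $x$. For $\gamma\in H_S$, the series $I(p\,\mathsf e(p)\gamma)$ reduces to a unit times $\gamma$ on $S$, and to zero on $\tilde X$. For $\phi$ in a sector of $H_{\tilde X}$, the computation giving (3.2) shows that $I((p+\lambda)s\phi)$ reduces to a unit times $\phi$ on $\tilde X$. It reduces to zero on $S$, because $p+\lambda$ vanishes there and only integral $d$ contribute there. So the image of $P$ spans. ∎

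Fix this $\tau$ from now on. We next rewrite the restrictions of $I$ as integrals.

**Lemma 7.** *Let $\Phi=\phi(w,z)e^{\varphi(w)/z}$, where $\phi$ and $\varphi$ are power series. At the critical point $w=O(y)$, and for a suitable square root of the Hessian,*
$$\int y^{w/z}\mathsf G(w)\Phi(w)=\sum_{l\ge0}\frac{y^l}{l!\,z^l}\Phi(lz).$$

*Proof.* For $\Phi=1$, the left side $f$ is $e^{y/z}$ times a series in $z/y$ with constant term $1$. Since $w\mathsf G(w)=\mathsf G(w-z)$, it satisfies $z\partial_yf=f$. So $f=e^{y/z}$. Applying $(zy\partial_y)^i$ gives the case $\Phi=w^i$.

In general, remove $\varphi(0)$ and absorb $e^{\varphi'(0)}$ into $y$. Then $\Phi(\varepsilon w,\varepsilon z)$ is a power series in $\varepsilon$ whose coefficients are polynomial in $w$ and $z^{\pm1}$. So the identity holds for it to every order in $\varepsilon$. After division by $e^{y/z}$, the variable $\varepsilon$ only records total degree in $(y,z)$, and we may set $\varepsilon=1$. ∎

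Put $\Theta_F=\mathsf G_F\cdot I|_F$. By (4.2) and Proposition 6,
$$\Theta_F=e^{\sigma_F/z}B_FP,\qquad\text{and hence}\qquad\sigma_F=\operatorname{Res}_{z=0}\log\Theta_F(1).\tag{5.2}$$

On $S$, at $y=0$, only the terms with $d\in\mathbb Z_{\ge0}$ survive. Lemma 7 gives
$$\Theta_S(\alpha)=\sum_{d\ge0}\frac{x^d}{d!\,z^d}(\alpha_S\mathsf G_N)(dz-\lambda)=\int_{p_*}x^{(p+\lambda)/z}\mathsf G(p+\lambda)\,\mathsf G_N(p)\,\alpha_S(p).\tag{5.3}$$
Here $p_*=-\lambda+O(x)$ is a root of
$$(p+\lambda)\,p^{r-1}\prod_i a_i^{a_i}=-x.\tag{5.4}$$

On $X_\infty$, only the terms with $d=-k\le0$ survive. Writing $e=k+l$, we get
$$\Theta_\infty(\alpha h^j)=\sum_{k\ge0}x^{-k}C_k(\alpha)\,b_{k,j},\tag{5.5}$$
$$b_{k,j}=\sum_{l\ge0}\frac{y^{k+l}}{l!\,z^l}\,h^j\mathsf G(h)\Big|_{h=(k+l)z-\lambda}=\int_{h_-}y^{(h+\lambda)/z}\,h^j\,\mathsf G(h)\,\mathsf G(h+\lambda-kz).$$
Here $h_-=-\lambda+O(y)$ is a root of
$$h(h+\lambda)=y.\tag{5.6}$$

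## 6. Galois conjugation

Let $\Bbbk$ be the algebraically closed field of Puiseux series in $x$ over $\overline{\mathbb C(\lambda)}$. Identity (4.1) holds over $\Bbbk[[y]]$.

The left side of (4.1) is defined over a much smaller ring. Since $W$ is proper, its invariants are polynomial in $\lambda$, and so are the coefficients of $\tau$. Homogeneity then bounds the power of $x$ accompanying each power of $y$ in a given correlator. Hence the correlators of $Z_W^\tau$ lie in
$$\mathfrak o=\mathbb C[\lambda,x^{\pm1/M}][[y]].$$
The same holds for the coefficients of $P$. Let $K$ be the fraction field of $\mathfrak o$.

**Definition.** Let $F=X$ or $S$. An *$F$-factor* of a potential $Z$ on $H_W$ is a pair $(\sigma,B)$, with $B:H_W[[z]]\to H_F[[z]]$, such that
$$Z\propto(B,B')^\#\big(Z_F^\sigma[B1]\cdot Z'\big)$$
for some symplectic isomorphism $(B,B')$ and some potential $Z'$ on the target of $B'$.

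If this holds for one completion $B'$, it holds for every completion, because two completions differ by a symplectic map of the second summand. Replacing $B$ by $-B$ preserves the property.

By §§2.1 and 2.3, each coefficient of the defining identity is a finite polynomial identity over $\mathbb C$. Therefore:

> A field automorphism fixing $\mathbb C(\lambda)$ and the correlators of $Z$ takes $F$-factors of $Z$ to $F$-factors of $Z$.

By (4.1), $(\sigma_\infty,B_\infty)$ and $(\sigma_S,B_S)$ are factors of $Z_W^\tau$. To describe their conjugates, put $q=x/\lambda$ and
$$\rho(p)=\lambda^{1/2+p/z}\,e^{-(\lambda-\lambda\log\lambda)/z}\,\mathsf G(p+\lambda).$$
Then $\log\rho\in z^{-1}\lambda^{-1}\mathbb C[p,z][[\lambda^{-1}]]$, and $\rho(-kz)=\prod_{0\le i<k}(1-iz/\lambda)$. Let $\mathcal F_j(\rho\alpha)$ denote the expressions of §3.2 with the extra factor $\rho$. For $j\ge1$, this factor deforms the phase and the critical point. Write $F_0=X$ and $F_j=S$ for $j\ge1$.

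**Lemma 8.** *For $0\le j\le r-1$, the potential $Z_W^\tau|_{y=0}$ has an $F_j$-factor $(\sigma_j^\lambda,B_j)$ over $\Bbbk$ such that, for suitable branch choices,*
$$e^{\sigma_j^\lambda/z}B_jP\alpha=\lambda^{-1/2}\mathcal F_j(\rho\alpha)\qquad(\alpha\in\mathcal A).\tag{6.1}$$

*Proof.* By Proposition 6, finitely many vectors $P(\alpha h^i)$ form a basis of $H_W[[z]]$, both over $K[[z]]$ and over $\Bbbk[[y,z]]$. So a map $B$ and its conjugates are determined by their composites with $P$.

*The case $j\ge1$.* At $y=0$, the potential and $P$ are defined over $K_0=\mathbb C(\lambda,x^{1/M})$. The polynomial (5.4) is irreducible over $K_0$, because it is linear in $\lambda$ with coprime coefficients. So automorphisms of $\Bbbk/K_0$ take $p_*$ to each of the other $r-1$ roots.

By (5.2) and (5.3), the data of $\sigma_S$ and the coefficients of $B_SP$ are rational in $\lambda$, $p_*^{1/M}$ and the square root of the Hessian. Their conjugates are the same Laplace expansion, taken at the other roots. Those roots solve $(1+p/\lambda)p^{r-1}\prod a_i^{a_i}=-q$, and they are the deformations of $p_1,\dots,p_{r-1}$. Up to a factor $e^{c/z}$ with $c$ a scalar independent of $p$, the integrand of (5.3) is $\lambda^{-1/2}q^{p/z}\rho\,\mathsf G_N\alpha_S$. The scalar part of $\sigma$ is irrelevant, so we obtain (6.1).

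*The case $j=0$.* The ring $\mathfrak o$ is regular, hence integrally closed. The second root $h_+=y/\lambda+\cdots$ of (5.6) does not lie in $\mathfrak o$. So (5.6) is irreducible over $K$. Choose an automorphism $\chi$ of an algebraic closure of $\Bbbk((y))$ that fixes $K$ and takes $h_-$ to $h_+$.

The integrals $b_{k,j}$ have a common scalar critical value. Their regular parts $\bar b_{k,j}$ lie in $(2h_-+\lambda)^{-1/2}\mathbb C(\lambda,h_-)[[z]]$. Let $\sigma'$ be the nilpotent part of $\sigma_\infty$. By (5.2) and (5.5),
$$e^{\sigma'/z}B_\infty P(\alpha h^j)=\sum_kx^{-k}C_k(\alpha)\bar b_{k,j},\qquad \sigma'=\operatorname{Res}_{z=0}\log\sum_kx^{-k}C_k(1)\frac{\bar b_{k,0}}{\bar b_{0,0}}.$$
Each power of $z$ involves only finitely many $k$, so $\chi$ can be applied term by term. Also $\sigma'\in H^{\ge4}(X)$, so its character is trivial.

Up to a common sign, $\chi\bar b_{k,j}$ is the regular part of the same integral taken at $h_+$. By Lemma 7, this is the regular part of
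$$\sum_{l\ge0}\frac{y^l}{l!\,z^l}(lz)^j\,\mathsf G(\lambda+(l-k)z).$$
It is a power series in $y$ with constant term $\delta_{j0}\lambda^{k-1/2}\rho(-kz)$. Hence the factor $(\chi\sigma',\pm\chi B_\infty)$ is defined over $\Bbbk[[y]]$, and its value $(\sigma_0^\lambda,B_0)$ at $y=0$ satisfies (6.1). The scalar term of $B_01$ is $\lambda^{-1/2}\ne0$.

It remains to check that the factor property survives setting $y=0$. The kernel of $\chi B_\infty$ is a free orthogonal summand over $\Bbbk[[y,z]]$. In a basis, its Gram matrix has the form $\eta_0C$, with $\eta_0$ constant, $C=C^*$, and $C\equiv\mathrm{id}$ modulo $(y,z)$. Changing basis by $C^{-1/2}$ gives a symplectic completion defined over $\Bbbk[[y]]$. With this completion, the defining identity holds over $\Bbbk[[y]]$, and we may set $y=0$. ∎

**Lemma 9.** *At $y=0$, the map $(B_\infty,B_S,B_0,\dots,B_{r-1})$ is a symplectic isomorphism. Moreover, $Z_W^\tau$ is proportional to its $\#$-action on the product of these $r+2$ factors.*

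*Proof.* Each of the maps satisfies $BB^*=\mathrm{id}$. We show that they are mutually orthogonal.

Let $\theta=x\partial_x+y\partial_y$. Let $U$ be vertical quantum multiplication by $p+h+\theta\tau$; it is self-adjoint and defined over $K$. The divisor equation gives $(z\theta+p+h)\circ L^W_\tau=L^W_\tau\circ(z\theta+U)$. By (4.2), each of $B=B_\infty,B_S$ satisfies
$$BU=z\,\theta(B)+\nu B,\qquad \nu=\theta\sigma_F+(p+h)|_F\in H^*(F).\tag{6.2}$$
Differentiating the critical values shows that the scalar part of $\nu$ is $h_-$ for $B_\infty$, and is $p_*$ for $B_S$ at $y=0$.

A derivation extends uniquely to an algebraic extension, so (6.2) is preserved by the conjugations in Lemma 8. Thus, at $y=0$, all $r+2$ maps satisfy an equation of the form (6.2). The scalar parts of their classes $\nu$ are $-\lambda$, $0$ and the $r$ roots of (5.4). These are pairwise distinct.

For two different maps $B,B'$, the product $C=BB'^*$ satisfies
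$$z\,\theta C+\nu C-C\nu'=0.$$
The lowest nonzero $z$-coefficient of $C$ would intertwine $\nu$ and $\nu'$, whose spectra are disjoint. So $C=0$.

The combined map therefore has its adjoint as a right inverse. By (3.1), $H_W$ has rank $2\dim H_X+r\dim H_S$. So the combined map is a symplectic isomorphism.

Apply its inverse to $Z_W^\tau|_{y=0}$ and call the result $Z''$. For each block, the other blocks form a completion. So $\log Z''$ minus the logarithm of that block's factor is independent of that block's variables. Hence $\log Z''$ minus the sum of all $r+2$ logarithms is constant. ∎

## 7. Proof of Theorem 4

Set $y=0$ and $\mathbf B=(B_0,\dots,B_{r-1})$. Both $\tilde A$ and $\mathbf B$ complete $(B_\infty,B_S)$ to a symplectic isomorphism. So $\mathbf B=R'\tilde A$ with $R'$ symplectic. Compare (4.1) with Lemma 9 and cancel the two common factors:
$$Z^{\tilde u}_{\tilde X,\mathrm{tw}}[\tilde A1]\ \propto\ R'^{\,\#}\prod_{j=0}^{r-1}Z_{F_j}^{\sigma_j^\lambda}[B_j1].\tag{7.1}$$
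We now let $\lambda\to\infty$ with $q=x/\lambda$ fixed. Say that a coefficient *has a limit* if it lies in $\mathbb C[[\lambda^{-1/M}]]((q^{1/M}))$. Its limit is its image under the ring homomorphism $\lambda^{-1/M}\mapsto0$.

**Normalization.** Let $\mathsf N$ act as $\lambda^f$ on each sector of $\tilde X$ where the normal bundle $\mathcal O(-D)$ has age $f$. By Riemann–Roch, the twisting class in genus $g$ and $p$-degree $d$ is
$$\lambda^{g-1-d+\sum f}\,\big(1+O(\lambda^{-1})\big),$$
where the sum is over the markings. Let "norm" denote the theory twisted by the second factor only, with Novikov variable $q$. Its limit is the ordinary theory of $\tilde X$.

Multiply the genus-$g$ correlators in (7.1) by $\lambda^{1-g}$. We have $\lambda(a,b)_{\mathrm{tw}}=(\mathsf Na,\mathsf Nb)_{\mathrm{norm}}$. Using this and the power of $c$ in (2.2), we obtain
$$Z_{\mathrm{norm}}^{\mathsf N\tilde u}[\mathsf N\tilde A1]\ \propto\ (R^\lambda)^\#\prod_jZ_{F_j}^{\sigma_j^\lambda}[\lambda^{1/2}B_j1],\qquad R^\lambda=\lambda^{1/2}R'\mathsf N^{-1}.\tag{7.2}$$

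**The left side.** Put $L^\lambda=L^{\mathrm{norm}}_{\mathsf N\tilde u}$. Propositions 5 and 6 give
$$\mathsf N\,I(\alpha)|_{\tilde X}=L^\lambda\,\mathsf N\tilde AP\alpha.\tag{7.3}$$
The left side of (7.3) is $\tilde I(\alpha)$ with its $d$-th term multiplied by $\lambda^{\lceil d\rceil}[p+\lambda]_d=1+O(\lambda^{-1})$. So its limit is $\tilde I(\alpha)$.

Compose (7.3) with $s$. By (3.2), the left side becomes a power series in $q^{1/M}$ whose constant term is regular in $z$ and congruent to the identity modulo $\lambda^{-1}$. The right side is its Birkhoff factorization. The recursion computing that factorization inverts only the constant term. Therefore $L^\lambda$ and $\mathsf N\tilde APs$ have limits, namely $\tilde L$ and $\tilde P$, and so do their inverses.

The class $\mathsf N\tilde u$ is the $z^{-1}$-coefficient of $L^\lambda1$. So it has a limit $\tau'$, and $\tilde L=L_{\tau'}$. By (7.3), $\mathsf N\tilde AP\alpha$ has limit $\tilde L^{-1}\tilde I(\alpha)$, which is therefore regular in $z$.

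For $\alpha=1$, this limit is also of the form $1+O(z^{-1})$, so it equals $1$. Since $\tilde I(1)=1+\tilde\tau/z+\cdots$, we get $\tau'=\tilde\tau$. This proves part 1. Since $P1=1$, it also shows that $\mathsf N\tilde A1\to1$.

Both $\mathsf N\tilde u$ and $\mathsf N\tilde A1-1$ have positive order in $q$. The sums defining the left side of (7.2) therefore converge $q$-adically, and its limit is $Z_{\tilde X}^{\tilde\tau}$.

**The right side.** Since $\rho\to1$, equation (6.1) shows that the data of $\sigma^\lambda_j$ tend to those of $\sigma_j$, and that
$$\lambda^{1/2}B_jP\alpha\ \longrightarrow\ e^{-\sigma_j/z}\mathcal F_j(\alpha).$$
By definition, $R^\lambda\,\mathsf N\tilde AP\alpha=\lambda^{1/2}\mathbf BP\alpha$. Composing with $s$ shows that $R^\lambda$ has limit $R$. So $R$ is regular in $z$ and symplectic. Taking the limit for arbitrary $\alpha$ gives the identity in part 2.

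Finally, $\lambda^{1/2}B_j1\to R_j1$, whose scalar term is nonzero. Each correlator on the right side of (7.2) is a polynomial in quantities that have limits. The limit of (7.2) is part 3. ∎

## 8. Proofs of the corollaries

### Corollary 1

The objects $\tilde L$, $R$, $\sigma_j$ and $\tilde\tau$ are built from the classical data. Theorem 4 expresses every correlator of $Z^{\tilde\tau}_{\tilde X}$ with $m\ge1$ as a finite sum of products of invariants of $X$ and $S$.

By (KM), inserting $[\tilde L^{-1}f_i]_+$ gives the descendant correlators with background $\tilde\tau$. If $n=1$, translation by $-\tilde\tau$ converges $q$-adically and removes the background. The divisor and dilaton equations give the invariants with fewer markings. A curve class on $\tilde X$ is determined by its image in $X$ and its $p$-degree, so we obtain each invariant separately.

Conversely, applying $(R^{-1})^\#$ to $Z^{\tilde\tau}_{\tilde X}$ isolates $Z_X^{\sigma_0}[R_01]$. The classes $\sigma_0$ and $R_01-1$ are nilpotent. Undoing the translation and applying the quantization of $e^{\sigma_0/z}$ recovers the theory of $X$. ∎

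### Homogeneity

For a target $Y$, put
$$\ell_Y=z\partial_z+\tfrac12+\mu_Y-c_1(Y)/z,\qquad \mu_Y=\deg-\tfrac12\dim Y.$$
Here $\deg$ is the age plus either half the cohomological degree or the first Hodge index. What follows holds for both choices. Define $\ell$ on $\mathcal A[z^{\pm1}]$ in the same way, using ages in $X$, $\deg p=1$, and the class $c_1(X)+(r-1)p$. We claim that
$$\ell_{\tilde X}\tilde I=\tilde I\ell,\qquad \ell_{F_j}\mathcal F_j=\mathcal F_j\ell.$$

The $d$-th term of $\tilde I$ lowers degree by $(r-1)d$ and replaces $p$ by $p+dz$. Since $c_1(\tilde X)=c_1(X)+(r-1)p$, the first identity follows. Similarly, $C_k$ raises degree by $(r-1)k$ and replaces $p$ by $-kz$, which gives the case $j=0$.

For $j\ge1$, use $(z\partial_z+w\partial_w)\mathsf G=-(w/z+\frac12)\mathsf G$. The grading operator in $z$, $p$ and $H^*(S)$ multiplies $q^{p/z}\mathsf G_N\,dp/\sqrt z$ by
$$\sum_if_i-\frac n2-\frac{c_1(N)+(r-1)p}{z}.$$
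This is exactly the difference between $\ell$ and the operator formed with the ages, dimension and first Chern class of $S$. The claim follows.

The image of $\tilde L^{-1}\tilde I$ spans, so Theorem 4(2) gives
$$R\,(\tilde L^{-1}\ell_{\tilde X}\tilde L)\,R^{-1}=\bigoplus_je^{-\sigma_j/z}\,\ell_{F_j}\,e^{\sigma_j/z}.\tag{8.1}$$

### Corollary 2

Let $\mathbb L$ be the fundamental solution defined like $L$, but using all curve classes. For formal $t\in H_{\tilde X}$ and $t_j\in H_{F_j}$, put
$$\mathbb M(t)=\tilde L^{-1}\mathbb L^{\tilde X}_{\tilde\tau+t},\qquad \mathbb M_j(t_j)=e^{-\sigma_j/z}\mathbb L^{F_j}_{\sigma_j+t_j}.$$
By (KM), these are the fundamental solutions of the potentials in Theorem 4. They equal the identity at $Q=t=t_j=0$, and each coefficient is polynomial in $z^{-1}$. The tangent spaces of the corresponding Lagrangian cones are $\mathbb M(t)H_{\tilde X}[[z]]$ and $\mathbb M_j(t_j)H_{F_j}[[z]]$; see [G2].

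The genus-zero part of Theorem 4(3) says that $R$ maps the first cone to the product of the others. Hence there are series $t_j(t)$ over $\mathbb C[q^{\pm1/M}][[Q,t]]$, vanishing at $Q=t=0$, such that
$$\Psi=\Big(\bigoplus_j\mathbb M_j(t_j(t))\Big)^{-1}R\ \mathbb M(t)$$
is regular in $z$. The map $\Psi$ is symplectic. It intertwines the connections in the $t$-directions because $R$ is constant. It does so in the $Q$-directions because $R$ and $\tilde L$ are $H^2(X)$-linear, and in the $z$-direction by (8.1).

At $z=0$, $\Psi$ conjugates quantum multiplication by $a$ into quantum multiplication by $(\partial_at_j)_j$. So the Jacobian of $t\mapsto(t_j)$ is injective at the origin. By (3.1) it is invertible, and it identifies the quantum cohomology algebras. ∎

### Corollary 3

Put $\ell_{k,Y}=z^{-1}(z\ell_Y)^{k+1}$ for $k\ge-1$, using the Hodge grading. The Virasoro operators are the quantizations $\hat\ell_{k,Y}$, with the constant in $\hat\ell_{0,Y}$ fixed by the commutation relations [G1, JT]. The constraints say that they annihilate the total descendant potential $\mathcal D_Y$.

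It is enough that each $\hat\ell_{k,Y}\mathcal D_Y/\mathcal D_Y$ be independent of $t$. Indeed, all commutators then annihilate $\mathcal D_Y$, and every Virasoro operator is a multiple of a commutator. This weaker condition is covariant under quantized symplectic transformations, since conjugation commutes with quantization up to constants [G1, CGT].

By (KM), the constraints for $\tilde X$ are thus equivalent to the weaker condition for $Z^{\tilde\tau}_{\tilde X}$ and the operators $\tilde L^{-1}\ell_{k,\tilde X}\tilde L$.

Likewise, the constraints for $F_j$, with curve classes pushed forward to $X$, are equivalent to the weaker condition for $Z_{F_j}^{\sigma_j}[R_j1]$ and the operators $e^{-\sigma_j/z}\ell_{k,F_j}e^{\sigma_j/z}$, with dilaton shift $zR_j1$. No convergence question arises here. The $H^2$-part of $\sigma_j$ rescales Novikov variables, the scalar $c$ rescales $\hbar$ and $t$, and the remaining dependence is coefficientwise polynomial.

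By (8.1) and Theorem 4, the condition for $\tilde X$ is equivalent to the condition for the product of the $r$ factors. The operators for the product are sums of operators in disjoint sets of variables. So the condition holds for the product exactly when it holds for each factor. This proves the first two assertions.

By weak factorization [AKMW], birational smooth projective varieties of dimension at most three are connected by blowups and blowdowns of smooth projective varieties along points and smooth curves. Points and curves satisfy the Virasoro constraints [K, OP]. The last assertion follows. ∎
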